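\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\begin{abstract}
Let $S$ be a smooth projective surface in positive characteristic whose Picard number is smaller than its second Betti number. We show that curves of geometric genus $g$ on $S$ move in families of dimension at most $g$, that Mumford's dimension bound for rational equivalence classes of zero-cycles holds on $S$, and that no symmetric power of $S$ is uniruled.
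\end{abstract}

\title[Families of curves and zero-cycles]{Families of curves and zero-cycles on surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

\subsection*{Background}

A nonzero holomorphic $2$-form on a smooth complex projective surface $S$ limits the ways in which cycles on $S$ can move. There are two classical instances of this principle.

The first concerns zero-cycles. Mumford \cite{Mum68} showed that the induced $2$-form on $\Sym^nS$ vanishes along rational equivalence classes. Where this form is nondegenerate, such a class therefore has dimension at most $n$. For K3 surfaces, and more generally for hyperk\"ahler manifolds, the argument was refined by Voisin \cite{Voi16}: a subvariety swept out by $i$-dimensional families of rationally equivalent points has codimension at least $i$.

The second concerns curves. Suppose that an integral curve of geometric genus $g$ moves on $S$, and let $\nu\colon C\to S$ be the normalization of a general member of the family. The tangent space of the family injects into $H^0(C,\omega_C\otimes\nu^*\omega_S^{-1})$, hence into $H^0(C,\omega_C)$. The family thus has dimension at most $g$. Estimates of this kind go back to Arbarello--Cornalba \cite{AC81} and Zariski \cite{Zar82}; see \cite{DS17} for a modern account.

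Both arguments differentiate a map which may be inseparable in characteristic $p$, and both conclusions can then fail. For $p\geq3$ the Fermat surface of degree $p+1$ carries a nonzero $2$-form, yet it is unirational by \cite{Shi74}. Bloch \cite[Appendix to Lecture 1]{Blo10} replaced the existence of a $2$-form by the condition
$$ \rho(S)<b_2(S), $$
which is equivalent to it over the complex numbers. He proved in every characteristic that the Chow group of zero-cycles of such a surface is not representable. This result is qualitative, and gives neither of the two dimension bounds.

Bounds for families of curves in characteristic $p$ are known on special surfaces. Tyomkin \cite{Tyo13} obtained Zariski's bound on toric surfaces by tropical methods. On K3 surfaces, Chen, Gounelas and Liedtke \cite[\S2]{CGL22} proved the lower bound $g$ in every genus, and treated the upper bound for $g\leq1$ when the surface is not uniruled. In the opposite direction, Zou \cite{Zou26} has recently shown that all supersingular K3 surfaces of Artin invariant at most $9$ are unirational, so that the upper bound fails on them for $g=0$.

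\subsection*{Main result}

These results suggest that Bloch's condition should control the dimensions as well:

\begin{question}\label{ques}
Let $S$ be a smooth projective surface over an algebraically closed field of characteristic $p>0$ with $\rho(S)<b_2(S)$.
\begin{itemize}
\item Do rational equivalence classes in $\Sym^nS$ satisfy the dimension bounds of characteristic zero?
\item Does every family of curves of geometric genus $g$ on $S$ have dimension at most $g$?
\end{itemize}
\end{question}

We answer both parts, with no assumption on $p$, on separability, or on the ordinarity or liftability of $S$.

\begin{theorem}[Theorems \ref{thm:cycles}, \ref{thm:curves}]\label{thm:intro}
For every surface $S$ as in Question \ref{ques}, the following hold:
\begin{itemize}
\item over an uncountable ground field, a subvariety of $\Sym^nS$ swept out by $i$-dimensional families of rationally equivalent cycles has codimension at least $i$;
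\item $\Sym^nS$ is not uniruled for any $n\geq1$;
\item a family of curves of geometric genus $g$ on $S$ has dimension at most $g$.
\end{itemize}
\end{theorem}

All three statements follow from one inequality (Proposition \ref{prop:key}). If $n$ points of $S$ generate a field of transcendence degree $n+e$, then their sum is not rationally equivalent to a cycle defined over a field of transcendence degree less than $2e$.

To prove it we use an $\ell$-adic class in place of the $2$-form, since such a class survives inseparable pullbacks. The proof has two steps. The first is the argument of Bloch \cite{Blo10} and Bloch--Srinivas \cite{BS83}, applied to a class of degree zero on all curves. For such a class it gives an identity on a projective parameter space, and not just on an open subset, so that we can take high cup powers. The second step replaces the nondegeneracy of Mumford's form by a hard Lefschetz property on $S^n$. The use of Lefschetz operators which do not come from ample classes is familiar from Looijenga--Lunts \cite{LL97}.

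The bound for curves is attained on K3 surfaces. The condition $\rho<b_2$ cannot be weakened to non-uniruledness, as supersingular abelian surfaces show. In Theorem \ref{thm:kodaira} we determine exactly when the bound holds on abelian surfaces, on Enriques surfaces in odd characteristic, and on K3 surfaces with one exception. We do not decide the case of supersingular K3 surfaces of Artin invariant $10$ in odd characteristic. There the failure of the bound for $g=0$ would follow from the remaining case of Artin's unirationality conjecture.

The two steps of the proof occupy \S\ref{sec:classes} and \S\ref{sec:sym}. Families of curves are treated in \S\ref{sec:curves}, and the three special classes of surfaces in \S\ref{sec:kodaira}. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties are integral. We fix a prime $\ell\neq p$ and write $H^i(Y)$ for \'etale cohomology with coefficients in $\QQ_\ell$, ignoring Tate twists.

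\section{Numerically trivial classes}\label{sec:classes}

We begin with the classes which will play the role of $2$-forms.

\begin{definition}
Let $Y$ be a smooth projective variety over $k$. A class $t\in H^2(Y)$ is \emph{numerically trivial} if $\nu^*t=0$ for every morphism $\nu\colon C\to Y$ from a smooth projective curve. We denote the space of such classes by $T(Y)$.
\end{definition}

\begin{lemma}\label{lem:T}
Let $Y$ and $Y'$ be smooth projective varieties.
\begin{enumerate}[(a)]
\item For every morphism $f\colon Y'\to Y$ we have $f^*T(Y)\subseteq T(Y')$.
\item A class in $T(Y)$ which is a $\QQ_\ell$-linear combination of divisor classes is zero.
\item If $S$ is a smooth projective surface with $\rho(S)<b_2(S)$, then there is a class $t\in T(S)$ with $t^2\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definition.

For (b), let $D_1,\dots,D_\rho$ be a basis of the group of divisors modulo numerical equivalence. A numerically trivial divisor has a nonzero multiple which is algebraically trivial by \cite[Theorem 9.6.3]{Kle05}, so its class in $H^2(Y)$ vanishes. Hence the classes of the $D_i$ span the space generated by all divisor classes. Choose $1$-cycles $C_j$ with rational coefficients such that $D_i\cdot C_j=\delta_{ij}$. If $\sum\lambda_i[D_i]$ lies in $T(Y)$, then evaluation on $C_j$ gives $\lambda_j=0$.

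For (c), note that $T(S)$ is the orthogonal complement of the span of the divisor classes. By Poincar\'e duality and (b), it has dimension $b_2(S)-\rho(S)>0$, and the cup product on it is nondegenerate. A nonzero symmetric bilinear form over $\QQ_\ell$ has a non-isotropic vector.
\end{proof}

We recall that for a variety $X$ over a field $K$ and any field extension $K\subseteq L$, the map
\begin{equation}\label{eqn:inj}
\CH_0(X)_\QQ\longrightarrow\CH_0(X_L)_\QQ
\end{equation}
is injective; see \cite[Appendix to Lecture 1]{Blo10}. The next lemma is Bloch's argument in the form that we need.

\begin{lemma}\label{lem:bloch}
Let $S$ be a smooth projective surface and $Y$ a smooth projective variety with generic point $\eta$. Let $a_1,\dots,a_r\colon Y\to S$ be morphisms and $m_1,\dots,m_r$ integers. Assume that
$$ \sum_j m_j[a_j(\eta)]=0\quad\text{in }\CH_0(S_\Omega)_\QQ $$
for some field $\Omega$ containing $k(Y)$. Then for every $t\in T(S)$ we have
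$$ \sum_j m_j\,a_j^*t=0\quad\text{in }H^2(Y). $$
\end{lemma}

\begin{proof}
Let $\Gamma=\sum m_j\Gamma_{a_j}\in\CH^2(Y\times S)_\QQ$, where $\Gamma_{a_j}$ is the graph of $a_j$. The class in question is
$$ u=\pr_{Y*}\big(\cl(\Gamma)\cup\pr_S^*t\big). $$
By \eqref{eqn:inj}, the restriction of $\Gamma$ to $S_{k(Y)}$ is zero. Hence $\Gamma$ vanishes on $U\times S$ for some dense open subset $U\subseteq Y$, and therefore $u|_U=0$. By purity, the kernel of $H^2(Y)\to H^2(U)$ is spanned by the classes of the divisorial components of $Y\setminus U$. On the other hand $u\in T(Y)$ by Lemma \ref{lem:T}(a). Lemma \ref{lem:T}(b) now gives $u=0$.
\end{proof}

\section{Symmetric powers of surfaces}\label{sec:sym}

Let $S$ be a smooth projective surface over $k$, and let $p_1,\dots,p_n\colon S^n\to S$ be the projections. For $t\in H^2(S)$ we write
$$ t_n:=p_1^*t+\dots+p_n^*t\in H^2(S^n). $$
On a subvariety of codimension $c$ in a symplectic variety of dimension $2n$, the symplectic form has rank at least $2n-2c$. The following lemma is the cohomological counterpart of this fact.

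\begin{lemma}\label{lem:lefschetz}
Let $t\in H^2(S)$ satisfy $t^2\neq0$, and let $Z\subseteq S^n$ be a closed subvariety of codimension $c\leq n$. Then
$$ t_n^{\,2n-2c}\cup[Z]\neq0. $$
\end{lemma}

\begin{proof}
Put $E=H^0(S)\oplus H^2(S)\oplus H^4(S)$. The K\"unneth formula gives
$$ H^*(S^n)=W\oplus W',\qquad W=E^{\otimes n}, $$
where $W'$ is the sum of the K\"unneth components having at least one factor of odd degree. Both summands are stable under multiplication by $W$, and $W'$ is zero in degree $4n$. Write $[Z]=z+z'$ accordingly.

\textsc{Step 1.} We show that $z\neq0$. If $h$ is an ample class on $S$, then $h_n$ is an ample class on $S^n$ and lies in $W$. Thus
$$ h_n^{2n-c}\cup z=h_n^{2n-c}\cup[Z]\neq0. $$

\textsc{Step 2.} We show that multiplication by $t_n^{2n-2c}$ is injective on the part of $W$ of degree $2c$. Since $t^2\neq0$, there is a decomposition
$$ E=\langle1,t,t^2\rangle\oplus t^\perp,\qquad t^\perp\subseteq H^2(S). $$
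Let $\mathfrak{sl}_2(\QQ_\ell)$ act on the first summand by its irreducible representation of dimension $3$, with raising operator $t\cup-$, and trivially on the second. Then the raising operator is $t\cup-$ on all of $E$, and $H^j(S)$ has weight $j-2$.

On the tensor power $W$, the raising operator is $t_n\cup-$ and the part of degree $2c$ has weight $-(2n-2c)$. In a finite dimensional representation of $\mathfrak{sl}_2$ in characteristic zero, the $w$-th power of the raising operator is injective in weight $-w$ for every $w\geq0$. This proves the claim.

By the two steps, the component of $t_n^{2n-2c}\cup[Z]$ in $W$ is nonzero.
\end{proof}

Let $\Omega$ be an algebraically closed field containing $k$. For a tuple $x=(x_1,\dots,x_n)$ of points in $S(\Omega)$, we denote by $k(x)\subseteq\Omega$ the field generated by their coordinates. For the sake of Enriques surfaces we also allow a formal combination $\gamma=\sum c_jg_j$ of automorphisms of $S$ with integer coefficients. It acts by $\gamma_*=\sum c_jg_{j*}$ on cycles and by $\gamma^*=\sum c_jg_j^*$ on cohomology. The main case is $\gamma=\id$.

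\begin{proposition}\label{prop:key}
Assume that $(\gamma^*t)^2\neq0$ for some $t\in T(S)$. Let $x\in S^n(\Omega)$, and let $F$ be a field with $k\subseteq F\subseteq\Omega$. Suppose that
\begin{equation}\label{eqn:equiv}
\gamma_*\big([x_1]+\dots+[x_n]\big)=\sum_{j=1}^r m_j[y_j]\quad\text{in }\CH_0(S_\Omega)_\QQ
\end{equation}
for some integers $m_j$ and points $y_j\in S(F)$. Then
$$ \trdeg_kF\geq2\big(\trdeg_kk(x)-n\big). $$
In particular, this holds for $\gamma=\id$ whenever $\rho(S)<b_2(S)$.
\end{proposition}

\begin{proof}
Let $Z\subseteq S^n$ be the closure of the image of $x$. Its dimension is $d=\trdeg_kk(x)$, and we may assume $d>n$.

We first spread out the points. Take a projective model of $k(y)$ on which all $y_j$ extend to morphisms to $S$, and apply de Jong's theorem \cite[Theorem 4.1]{dJ96}. We obtain a smooth projective variety $B$ and morphisms $b_j\colon B\to S$. The field $k(B)$ is finite over $k(y)$, so we can embed it in $\Omega$ over $k(y)$. Then $b_j$ sends the generic point to $y_j$, and
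$$ \dim B\leq\trdeg_kF. $$
In the same way, starting with the compositum of $k(B)$ and $k(x)$ in $\Omega$, we obtain a smooth projective variety $Y$ with $k(Y)\subseteq\Omega$, together with morphisms
$$ f\colon Y\longrightarrow B,\qquad a=(a_1,\dots,a_n)\colon Y\longrightarrow S^n. $$
Here $f$ induces the inclusion of function fields and $a$ sends the generic point to $x$. In particular $a(Y)=Z$. None of these field extensions needs to be separable.

Put $s=\gamma^*t$ and $\beta=\sum m_jb_j^*t\in H^2(B)$. We apply Lemma \ref{lem:bloch} to the morphisms $g_j\circ a_i$ and $b_j\circ f$. By \eqref{eqn:equiv}, it gives
$$ a^*s_n=f^*\beta\quad\text{in }H^2(Y). $$

Suppose now that $2d-2n>\dim B$. Then $\beta^{2d-2n}=0$ for degree reasons, so that $a^*s_n^{2d-2n}=0$. Let $h$ be an ample class on $Y$ and put $e=\dim Y-d$. Then $a_*(h^e)=\lambda[Z]$ for some $\lambda>0$, and the projection formula yields
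$$ \lambda\,s_n^{2d-2n}\cup[Z]=a_*\big(a^*s_n^{2d-2n}\cup h^e\big)=0. $$
But $Z$ has codimension $c=2n-d<n$, and $2d-2n=2n-2c$. This contradicts Lemma \ref{lem:lefschetz}. The last assertion follows from Lemma \ref{lem:T}(c).
\end{proof}

We can now prove the statements about zero-cycles.

\begin{theorem}\label{thm:cycles}
Let $S$ be a smooth projective surface over $k$ with $\rho(S)<b_2(S)$, and let $n\geq1$.
\begin{enumerate}[(a)]
\item Assume that $k$ is uncountable, and let $Z\subseteq\Sym^nS$ be a closed subvariety. Suppose that every closed point of a dense open subset of $Z$ lies on a closed subvariety $P\subseteq Z$ of dimension $i$, all of whose closed points are rationally equivalent as cycles on $S$. Then
$$ i\leq\codim Z. $$
In particular, a closed subvariety of $\Sym^nS$ consisting of rationally equivalent cycles has dimension at most $n$.
\item The variety $\Sym^nS$ is not uniruled.
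\end{enumerate}
\end{theorem}

\begin{proof}
For (a), choose a countable algebraically closed subfield $k_0\subseteq k$ over which $S$, $Z$ and the given open subset are defined. The numbers $\rho$ and $b_2$ do not change under extensions of algebraically closed fields. We may therefore use Proposition \ref{prop:key} with ground field $k_0$ and $\Omega=k$.

Put $d=\dim Z$. Since $k$ has infinite transcendence degree over $k_0$, there is a point $z\in Z(k)$ which is generic over $k_0$. It lies on a subvariety $P$ as in the statement. Embed $Z$ in a projective space over $k_0$, and let $Z_0\subseteq Z$ be a linear section of dimension $d-i$, cut out by $i$ hyperplanes defined over $k_0$. As $P$ is projective of dimension $i$, there is a closed point $w\in P\cap Z_0$.

The cycles $z$ and $w$ are rationally equivalent. Since $S^n\to\Sym^nS$ is finite, the $n$ points of $z$ generate a field of transcendence degree $d$ over $k_0$, while those of $w$ generate a field of transcendence degree at most $d-i$. Proposition \ref{prop:key} gives
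$$ d-i\geq2(d-n), $$
that is, $i\leq2n-d$. The last assertion of (a) is the case $P=Z$.

For (b), suppose that there is a dominant rational map $\PP^1\times B\dashrightarrow\Sym^nS$ with $\dim B=2n-1$. Let $F$ be an algebraic closure of $k(B)$. We obtain a morphism $\varphi\colon\PP^1_F\to\Sym^nS_F$. Choose a smooth projective curve $\Gamma$ over $F$ and a finite morphism $q\colon\Gamma\to\PP^1_F$ such that $\varphi\circ q$ lifts to $(a_1,\dots,a_n)\colon\Gamma\to S_F^n$.

Let $\Omega$ be an algebraic closure of $F(\PP^1)$. For every $u\in\PP^1(\Omega)$ we have an equality of cycles
$$ \sum_ia_{i*}q^*[u]=(\deg q)\,\varphi(u). $$
Hence the class of $\varphi(u)$ in $\CH_0(S_\Omega)_\QQ$ does not depend on $u$. If $u$ is the generic point, then the points of $\varphi(u)$ generate a field of transcendence degree $2n$ over $k$. If $u=0$, they are defined over $F$. Proposition \ref{prop:key} gives $2n-1\geq2n$, a contradiction.
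\end{proof}

\section{Families of curves}\label{sec:curves}

In characteristic $p$ the genus of a regular curve can drop under field extension, so we measure it over an algebraically closed field.

\begin{definition}
A \emph{family of curves of geometric genus $g$} on a smooth projective surface $S$ is a closed subvariety $V$ of the Hilbert scheme of curves on $S$, whose geometric generic member is integral and has a normalization of genus $g$.
\end{definition}

Let $V$ be such a family and put $m=\dim V$. Let $K$ be an algebraic closure of $k(V)$, let $D\subseteq S_K$ be the generic member, and let
$$ \nu\colon C\longrightarrow S_K $$
be its normalization. We fix an algebraically closed field $\Omega$ of infinite transcendence degree over $K$. The next lemma says that sufficiently many points on a member of $V$ retain all $m$ parameters of the family.

\begin{lemma}\label{lem:points}
Let $n>\max(D^2,0)$, let $(u_1,\dots,u_n)\in C^n(\Omega)$ be generic over $K$, and put $x_i=\nu(u_i)$. Then
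$$ \trdeg_kk(x)=m+n. $$
\end{lemma}

\begin{proof}
Since $\nu$ is finite, we have $\trdeg_kK(x)=m+n$. It remains to see that $k(V)$ is algebraic over $k(x)$.

Let $V^\circ\subseteq V$ be the open subset of geometrically integral curves. The members of $V^\circ$ containing $x_1,\dots,x_n$ form a closed subscheme of $V^\circ_{k(x)}$. Two distinct members of $V^\circ(\Omega)$ meet in at most $D^2$ points, and the $x_i$ are pairwise distinct. So $D_\Omega$ is the only $\Omega$-point of this subscheme. This point is therefore algebraic over $k(x)$.
\end{proof}

The sum of these points depends, up to rational equivalence, only on $D$ and on a point of the Jacobian of $C$. This gives the bound for curves.

\begin{theorem}\label{thm:curves}
Let $S$ be a smooth projective surface over $k$ with $\rho(S)<b_2(S)$. Then every family of curves of geometric genus $g$ on $S$ has dimension at most $g$.
\end{theorem}

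\begin{proof}
We use the notation of Lemma \ref{lem:points}. The class of $u_1+\dots+u_n$ is an $\Omega$-point of the $K$-variety $\Pic^n(C)$, which has dimension $g$. It is thus defined over an algebraically closed field $F$ with $K\subseteq F\subseteq\Omega$ and
$$ \trdeg_kF\leq m+g. $$
Since $F$ is algebraically closed, the class is represented by a divisor on $C_F$. Pushing forward along $\nu$, we find that $[x_1]+\dots+[x_n]$ is rationally equivalent to a cycle supported on $S(F)$. Proposition \ref{prop:key} and Lemma \ref{lem:points} now give
$$ m+g\geq2\big((m+n)-n\big)=2m. $$
Hence $m\leq g$.
\end{proof}

The method also applies when the numerically trivial class only exists on a double cover. The Jacobian is then replaced by a Prym variety.

\begin{theorem}\label{thm:prym}
Let $\pi\colon X\to S$ be an \'etale double cover of smooth projective surfaces, with covering involution $\iota$. Assume that there is a class $t\in T(X)$ with $\iota^*t=-t$ and $t^2\neq0$. Let $V$ be a family of curves of geometric genus $g$ on $S$, and put $C'=C\times_SX$. Then $\dim V\leq g$. If $C'$ is connected, then $\dim V\leq g-1$.
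\end{theorem}

\begin{proof}
Choose $u_1,\dots,u_n$ as in Lemma \ref{lem:points}, lift them to points $u_i'\in C'(\Omega)$, and let $x_i'$ be their images in $X(\Omega)$. Since $\pi$ is finite, we have $\trdeg_kk(x')=m+n$.

If $C'$ is disconnected, we take all $u_i'$ on one component, which is isomorphic to $C$. The proof of Theorem \ref{thm:curves}, carried out on $X$, gives $m\leq g$.

If $C'$ is connected, it has genus $2g-1$. The morphism
$$ 1-\iota\colon\Pic^n(C')\longrightarrow\Pic^0(C') $$
is invariant under translation by the image of $\Pic^0(C)$, which has dimension $g$. Its image therefore has dimension at most $g-1$. As before, it follows that
$$ (\id-\iota)_*\big([x_1']+\dots+[x_n']\big) $$
is rationally equivalent to a cycle supported on $X(F)$, where $\trdeg_kF\leq m+g-1$. Proposition \ref{prop:key} applies to $\gamma=\id-\iota$, because $\gamma^*t=2t$. It gives $m+g-1\geq2m$.
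\end{proof}

\section{K3, abelian and Enriques surfaces}\label{sec:kodaira}

We say that a surface \emph{satisfies the genus bound} if, for every $g\geq0$, all families of curves of geometric genus $g$ on it have dimension at most $g$. A uniruled surface does not satisfy the genus bound, since its rational curves move. We will use the following known results.

\begin{enumerate}[i)]
\item A K3 surface $X$ with $\rho(X)=22$ is called supersingular. The lattice $\NS(X)$ then has discriminant group $(\mathbb{Z}/p)^{2\sigma}$, where $1\leq\sigma\leq10$ is the Artin invariant. Such a surface is unirational if $\sigma\leq9$ by \cite[Theorem A]{Zou26}, and also if $p=2$ by \cite{RS78}.
\item On a K3 surface, the normalization map of an integral curve of geometric genus $g$ deforms in dimension at least $g$; see \cite[\S2]{CGL22}. Hence the curve belongs to a family of curves of geometric genus $g$ of dimension at least $g$.
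\item An abelian surface has $\rho=b_2=6$ if and only if it is supersingular. Over an algebraically closed field, any two supersingular abelian surfaces are isogenous; see \cite{Oor74}.
\item In the moduli space of smooth curves of genus $2$, the curves with supersingular Jacobian form a locus of dimension $1$; see \cite{MB81,IKO86}.
\end{enumerate}

The last of these gives surfaces without rational curves on which the genus bound fails. The example is the one underlying Moret-Bailly's pencils \cite{MB81}.

\begin{lemma}\label{lem:abelian}
Every supersingular abelian surface $A$ carries a family of curves of geometric genus $2$ of dimension $3$.
\end{lemma}

\begin{proof}
By iv), there are an algebraically closed field $K$ of transcendence degree $1$ over $k$, and a smooth curve $C$ of genus $2$ over $K$ with supersingular Jacobian, whose moduli point is not defined over $k$. By iii), there is an isogeny $\Pic^0(C)\to A_K$. Let $D\subseteq A_K$ be the image of an Abel--Jacobi copy of $C$.

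The differences of points of $D$ generate $A_K$, so the normalization of $D$ has genus at least $2$. By the Hurwitz formula, the map from $C$ to this normalization has separable degree $1$. The normalization is thus a Frobenius twist of $C$. It has genus $2$, and its moduli point is not defined over $k$.

Let $a\in A(\Omega)$ be generic over $K$, where $\Omega$ is an algebraic closure of $K(A)$. Let $V$ be the closure of the point $[D+a]$ in the Hilbert scheme of $A$, and let $F$ be the algebraic closure of $k(V)$ in $\Omega$. The moduli point of the normalization of $D+a$ is defined over $F$, so $K\subseteq F$. Hence both $D$ and $D+a$ are defined over $F$.

Since $D$ is not a translate of an elliptic curve, only finitely many translations carry $D$ to $D+a$. It follows that $a\in A(F)$. Therefore $F=\Omega$ and $\dim V=3$.
\end{proof}

Together with \S\ref{sec:curves}, this leads to the following classification.

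\begin{theorem}\label{thm:kodaira}
Let $S$ be a smooth projective surface over $k$.
\begin{enumerate}[(a)]
\item Let $S$ be a K3 surface. If $p$ is odd, assume that $S$ is not supersingular of Artin invariant $10$. Then $S$ satisfies the genus bound if and only if it is not uniruled. In that case every integral curve of geometric genus $g$ on $S$ belongs to a family of curves of geometric genus $g$ of dimension exactly $g$.
\item Let $S$ be an abelian surface. Then $S$ satisfies the genus bound if and only if it is not supersingular.
\item Let $S$ be an Enriques surface and let $p$ be odd. Then $S$ satisfies the genus bound if and only if it is not uniruled. In that case a family of curves of geometric genus $g$ has dimension at most $g-1$, unless the normalization of its generic member lifts to the K3 cover.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), assume that $S$ is not uniruled. By i) and our hypothesis we have $\rho(S)<22=b_2(S)$. Theorem \ref{thm:curves} gives the genus bound, and ii) gives the last assertion.

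Part (b) follows from iii), Theorem \ref{thm:curves} and Lemma \ref{lem:abelian}.

For (c), assume that $S$ is not uniruled. Let $\pi\colon X\to S$ be the K3 cover, with involution $\iota$. Recall that $\rho(S)=b_2(S)=10$, and that the lattice of divisors on $S$ modulo numerical equivalence is unimodular; see \cite{CD89}. Its pullback is a sublattice of $\NS(X)$ of rank $10$ whose discriminant is a power of $2$.

If $X$ were supersingular, then the form on $\NS(X)/p$ would have rank $22-2\sigma\geq10$, so that $\sigma\leq6$. By i), both $X$ and $S$ would then be unirational. Hence $\rho(X)<22$, and Lemma \ref{lem:T}(c) provides a class $t\in T(X)$ with $t^2\neq0$.

The class $t+\iota^*t$ lies in $T(X)$ and in $\pi^*H^2(S)$, which is spanned by divisor classes. By Lemma \ref{lem:T}(b) we get $\iota^*t=-t$. Theorem \ref{thm:prym} now gives both bounds.
\end{proof}

\begin{remark}
A K3 surface of finite height $h$ satisfies $\rho\leq22-2h$ by \cite{AM77}. So Theorems \ref{thm:cycles} and \ref{thm:curves} apply to all K3 surfaces of finite height, in every characteristic. On a supersingular K3 surface we have $T(S)=0$, and our method gives no information.
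\end{remark}

\end{document}
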